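\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{con}[equation]{Construction}
\newcommand{\FF}{\overline{\mathbb F}_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rb}{\overline r}
\newcommand{\Wcr}{W^{\mathrm{cr}}}
\newcommand{\Wexp}{W^{\mathrm{exp}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}

\title{Explicit Serre weights for $\GL_3$ via Wach modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

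\begin{abstract}
Let $p\geq5$ and let $K/\QQ_p$ be unramified. We prove that the modular, crystalline and explicit Serre weights of every semisimple representation $G_K\to\GL_3(\FF)$ coincide. No genericity is assumed. This settles, for $\GL_3$ over such $K$, the conjecture of Bhatt--Gee--Kisin and the crystalline lift conjecture of Gee--Herzig--Savitt.

In arbitrary dimension we determine the semisimple reductions of crystalline representations whose Hodge--Tate weights are regular and differ by less than $2p-2$. In dimension three we also describe the crystalline Serre weights of non-semisimple representations. The proofs use dimension estimates on spaces of Wach modules.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Overview}
The weight part of Serre's conjecture asks for the weights in which a mod $p$ Galois representation is modular. To a local representation $\rb\colon G_K\to\GL_n(\FF)$ one tries to attach three sets of Serre weights. The set $W(\rb)$, defined by Breuil--M\'ezard cycles, governs modularity. The set $\Wcr(\rb)$ records the Hodge--Tate weights of crystalline lifts. The set $\Wexp(\rb)$ is given by a recipe in the style of Serre. For $n=2$ and $p>2$ the three sets agree: see \cite{GK,GLS}, and \cite{BS} for a recipe valid for all reducible $\rb$.

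For $n\geq3$ the first two sets can differ, but they are expected to agree when $\rb$ is semisimple \cite[Conjecture 5.1.7]{GHS}. For semisimple $\rb$ and unramified $K$, Bhatt, Gee and Kisin \cite{BGK} have proposed a recipe which extends that of Herzig \cite{Her} to non-generic $\rb$. They prove $\Wcr(\rb)\subset\Wexp(\rb)$ and conjecture that all three sets are equal.

For $n=3$ and $K=\QQ_p$ the recipe is as follows. Up to twist, a Serre weight corresponds to Hodge--Tate weights $\lambda=(a+b,b,0)$ with $1\leq a,b\leq p$. Each $\nu\in\ZZ^3$ gives six inertial representations $\tau(\nu,w)$, $w\in S_3$, such as
\[
\omega^{-\nu_1}\oplus\omega^{-\nu_2}\oplus\omega^{-\nu_3}
\qquad\text{and}\qquad
\bigoplus_{i=0}^2\omega_3^{-p^i(\nu_1+p\nu_2+p^2\nu_3)}.
\]
The weight is predicted when $\rb|_{I_{\QQ_p}}\cong\tau(\nu,w)$, where either $\nu=\lambda$, or $a+b>p$ and $\nu=(p,b,a+b-p)$. In the second case $\rb$ usually has no evident crystalline lift of weight $\lambda$. The purpose of this paper is to construct these lifts and to show that the corresponding weights are modular.

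\subsection*{Crystalline lifts and the main results}
Throughout, $p\geq5$ and $K/\QQ_p$ is unramified. The three sets are defined in Sections~\ref{sec:weights} and~\ref{sec:explicit}.

\begin{thm}\label{thm:A}
For every continuous semisimple $\rb\colon G_K\to\GL_3(\FF)$ we have
\[
W(\rb)=\Wcr(\rb)=\Wexp(\rb).
\]
\end{thm}

This is \cite[Conjecture 1.6]{BGK} for $\GL_3$ over $K$. Together with the work of Bartlett--Le~Hung--Levin \cite{BLL} it has the following global consequence.

\begin{cor}\label{cor:global}
Let $\overline\rho\colon G_F\to\GL_3(\FF)$ be as in Theorem~\ref{thm:BLL}(2). Suppose that $p$ is unramified in $F$ and that $\overline\rho$ is semisimple at each place above $p$. Then $\overline\rho$ is modular of weight $\otimes_{v\mid p}\sigma_v$ if and only if $\sigma_v\in\Wexp(\overline\rho|_{G_{F_v}})$ for all $v\mid p$.
\end{cor}

The construction of lifts works in every dimension, in twice the Fontaine--Laffaille range. We write $\uparrow$ for the strong linkage order.

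\begin{thm}\label{thm:B}
Let $\lambda$ be a regular weight with $\lambda_{j,1}-\lambda_{j,n}<2p-2$ for every embedding $j$. A semisimple $\rb\colon G_K\to\GL_n(\FF)$ has a crystalline lift of weight $\lambda$ if and only if $\rb|_{I_K}\cong\tau(\nu,w)$ for some $w$ and some $\nu\uparrow\lambda$.
\end{thm}

For $n=3$ we can also describe $\Wcr(\rb)$ when $\rb$ is not semisimple. As in \cite{BS}, the description lies entirely in characteristic $p$.

\begin{thm}\label{thm:C}
Let $\rb\colon G_K\to\GL_3(\FF)$ be any continuous representation, and let $\lambda$ be restricted. Then $\rb$ has a crystalline lift of weight $\lambda$ if and only if it has a mod $p$ Wach module of some type $\nu\uparrow\lambda$. Moreover, every such Wach module lifts to a Wach module of type $\lambda$ in characteristic zero.
\end{thm}

We do not prove the conjecture of \cite{BGK} in full for $n\geq4$, and we do not determine $W(\rb)$ for non-semisimple $\rb$.

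\subsection*{Relation to earlier work}
For generic $\rb$, Theorem~\ref{thm:A} is known through \cite{EGH,LLHLM18,LLHLM20}. For all $n$ there is an analogue under a polynomial genericity condition \cite{LLHLM23}. Its proof locates semisimple points on components of local models, using \cite{BA}. The converse to the theorem of \cite{BGK} was known for $\GL_2(\QQ_p)$; see the introduction of that paper.

We use two recent results as inputs: the necessary condition of \cite{BGK}, and the Breuil--M\'ezard cycles of \cite{BLL}. In \cite[Remark 1.4(3)]{BLL} a computation of these cycles in terms of irreducible components is announced for unramified $K$. We do not use it. Our question is which semisimple representations lie on the cycles.

Producing characteristic zero points by comparing dimensions is a familiar idea; see for example \cite{BIP}. Spaces of Breuil--Kisin modules with weights at most $p$ are studied by dimension estimates in \cite{Bar,BLL}, the latter using a truncated monodromy operator. Here the weights exceed $p$, and we truncate the action of $\Gamma$.

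\subsection*{Method of proof}
There are three steps.

\subsubsection*{Step 1} A Wach module is a lattice with an action of $\Gamma$, identified with a modification of its own Frobenius pullback. We first forget the identification. The pairs consisting of a lattice and a modification of weight $\lambda$ then form an irreducible scheme $H_\lambda$, flat over $\ZZ_p$. An explicit computation modulo $p$ shows that its special fibre contains the pairs arising from all the $\tau(\nu,w)$.

\subsubsection*{Step 2} Restoring the identification imposes a known number of equations, which bounds the dimension from below. Modulo $p$ we bound it from above, using Hessenberg varieties. The estimate at a single embedding has an error term, but these errors cancel around the Frobenius cycle. The two bounds differ by one, so every point lifts. This gives Theorems~\ref{thm:B} and~\ref{thm:C}.

\subsubsection*{Step 3} For $n=3$ we examine when the estimate is sharp. Apart from one case, which is handled by an evident lift, we find that the semisimple points are limits of ordinary points of weight $\lambda$. Ordinary points have the Serre weight attached to $\lambda$, and having a given Serre weight is a closed condition.

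\section{Serre weights}\label{sec:weights}

Let $k$ be the residue field of $K$ and $f=[K:\QQ_p]$. Index the embeddings of $k$ as $\kappa_j$, $j\in\ZZ/f\ZZ$, with $\kappa_j^p=\kappa_{j-1}$. As in \cite{BGK}, the cyclotomic character has Hodge--Tate weight $-1$.

A \emph{weight} is a tuple $\lambda=(\lambda_j)_j$ with $\lambda_j=(\lambda_{j,1}\geq\dots\geq\lambda_{j,n})\in\ZZ^n$. It is \emph{regular} if the inequalities are strict, and \emph{restricted} if $1\leq\lambda_{j,i}-\lambda_{j,i+1}\leq p$ for all $i,j$. Its \emph{width} is $\max_j(\lambda_{j,1}-\lambda_{j,n})$. Twisting by crystalline characters, we shall always assume $\lambda_{j,n}=0$.

For restricted $\lambda$, let $V_\lambda$ be the semisimplified reduction of the algebraic representation of $\GL_n(\cO_K)$ with highest weights $\lambda_j-(n-1,\dots,0)$. Let $\sigma_\lambda$ be its irreducible constituent with the same highest weights.

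\begin{defn}
We write $\sigma_\lambda\in\Wcr(\rb)$ if $\rb$ has a crystalline lift with Hodge--Tate weights $\lambda$.
\end{defn}

Let $\cX_n$ be the Emerton--Gee stack \cite{EG23}. The next theorem is \cite[Theorem 1.3]{BLL}, together with the global result described in Remark 1.4(2) of that paper.

\begin{thm}[Bartlett--Le Hung--Levin]\label{thm:BLL}\hfill
\begin{enumerate}
\item There are unique cycles $\mathcal Z_\sigma$ on $\cX_{3,\mathrm{red}}$, indexed by Serre weights, with the following property. For each inertial type $\tau$, the special fibre of the potentially crystalline locus of weight $(2,1,0)$ and type $\tau$ has cycle $\sum_\sigma[\overline\sigma(\tau):\sigma]\mathcal Z_\sigma$. These cycles are effective.
\item Let $F$ be a CM field, split over $F^+$ at the places above $p$. Let $\overline\rho\colon G_F\to\GL_3(\FF)$ be automorphic for a definite unitary group and satisfy the Taylor--Wiles hypotheses of \cite{BLL}. Then $\overline\rho$ is modular of weight $\otimes_v\sigma_v$ if and only if $\overline\rho|_{G_{F_v}}$ lies in the support of $\mathcal Z_{\sigma_v}$ for each $v\mid p$.
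\end{enumerate}
\end{thm}

For $n=3$ we define $W(\rb)$ to be the set of $\sigma$ such that $\rb$ lies in the support of $\mathcal Z_\sigma$. In particular $\sigma\in W(\rb)$ is a closed condition on $\cX_3$. We need only the following standard properties.

\begin{prop}\label{prop:global}
Let $n=3$ and let $\lambda$ be restricted.
\begin{enumerate}
\item $W(\rb)\subset\Wcr(\rb)$.
\item If $\rb$ has a potentially diagonalisable crystalline lift of weight $\lambda$, and $V_\lambda$ is irreducible, then $\sigma_\lambda\in W(\rb)$.
\item If $\rb$ has an ordinary crystalline lift of weight $\lambda$, then $\sigma_\lambda\in W(\rb)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the globalisation of \cite[Corollary A.7]{EG14}, whose hypothesis is supplied by \cite[Theorem 6.4.4]{EG23}. It is a potentially diagonalisably automorphic $\overline\rho$, unramified outside $p$ and with adequate image, whose local components at $p$ are all $\rb$. Theorem~\ref{thm:BLL}(2) applies to it.

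A mod $p$ eigensystem of weight $\otimes_v\sigma_\lambda$ lifts to one of weight $\lambda$ and level prime to $p$. This gives (1).

In (2) and (3), the change of weight theorem (\cite[Theorem 4.4.1]{BLGGT}, in the form \cite[Theorem A.4.1]{BLGG}) gives an automorphic lift of $\overline\rho$ of weight $\lambda$ and level prime to $p$. Above $p$ it lies on the same component as the given lift. Hence $\overline\rho$ is modular of some constituent of $\otimes_vV_\lambda$, which proves (2). In (3) the automorphic lift is ordinary, so $\overline\rho$ is modular of weight $\otimes_v\sigma_\lambda$ by \cite[\S6.1]{GG}.
\end{proof}

\section{Explicit Serre weights in the semisimple case}\label{sec:explicit}

A \emph{move} on a multiset of integers replaces two entries $x,y$ by $x-mp,\ y+mp$, where $0<mp<x-y$. For dominant weights, $\nu\uparrow\lambda$ means that each $\nu_j$ is obtained from $\lambda_j$ by a sequence of moves. This is the order used in \cite{BGK}, since strongly linked dominant weights are joined by a chain of dominant weights; see \cite[Appendix A]{GHS} and \cite[\S2]{BGK}.

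Given $\nu\in(\ZZ^n)^f$ and $w\in S_n^f$, define $x_{j,i}\in\ZZ_{(p)}$ by
\begin{equation}\label{eq:x}
\nu_{j,i}=p\,x_{j-1,w_j(i)}-x_{j,i}.
\end{equation}
Put $\tau(\nu,w)=\bigoplus_i\omega_m^{-(p^m-1)x_{0,i}}$, where $m=n!f$ and $\omega_m$ is a fundamental character of niveau $m$ lying over $\kappa_0$.

Call a representation \emph{induced} if it is a direct sum of inductions of crystalline characters of unramified extensions of $K$. Such representations are potentially diagonalisable. There is an induced representation of weight $\nu$, with one summand for each cycle of $w_1\cdots w_f$, whose reduction restricts to $\tau(\nu,w)$ on $I_K$.

\begin{defn}
For semisimple $\rb$, we write $\sigma_\lambda\in\Wexp(\rb)$ if $\rb|_{I_K}\cong\tau(\nu,w)$ for some $w$ and some $\nu\uparrow\lambda$.
\end{defn}

The following is \cite[Theorem 1.2]{BGK}, in the form proved there for unramified $K$.

\begin{thm}[Bhatt--Gee--Kisin]\label{thm:BGK}
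If $r$ is crystalline of weight $\lambda$, then $\rb^{\mathrm{ss}}|_{I_K}\cong\tau(\nu,w)$ for some $w$ and some $\nu\uparrow\lambda$.
\end{thm}

We need two combinatorial lemmas. The first takes care of unramified twists.

\begin{lem}\label{lem:induced}
If $\rb$ is semisimple and $\rb|_{I_K}\cong\tau(\nu,w)$, then $\rb$ is the reduction of an induced representation of some weight $\nu'\uparrow\nu$.
\end{lem}

\begin{proof}
Relabel so that $x_{j,1}\geq\dots\geq x_{j,n}$ for each $j$. Suppose that $i<l$, that $x_{j,i}-x_{j,l}\in\ZZ$, and that $w_j(i)>w_j(l)$. Exchange the values $w_j(i)$ and $w_j(l)$, keep $x$ fixed, and redefine $\nu$ by \eqref{eq:x}. This does not change $\tau(\nu,w)$. It changes the multiset $\nu_j$ by a move, or not at all.

After finitely many exchanges, each $w_j$ preserves the order within each congruence class of the $x_{j,i}$ modulo $\ZZ$. Then each cycle of $w_1\cdots w_f$ meets each class at most once. So each summand of the associated induced representation has irreducible reduction. An irreducible mod $p$ representation is determined by its restriction to $I_K$ up to unramified twist. Twisting the summands therefore gives a lift of $\rb$.
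\end{proof}

\begin{lem}\label{lem:disjoint}
Let $\nu\uparrow\lambda$. Suppose that $\lambda$ is regular of width $<2p$, or that $n=3$ and $\lambda$ is restricted. Then $\nu_j$ is obtained from $\lambda_j$ by moves with $m=1$ on disjoint pairs of entries.
\end{lem}

\begin{proof}
If $n=3$ and $\lambda_j=(a+b,b,0)$ is restricted, a move exists only when $a+b>p$. It leads to $(p,b,a+b-p)$, which admits no further move.

In the other case each move replaces $p+a,\,b$ by $a,\,p+b$, with $0\leq b<a<p$. Let $c_a$ be the net number of entries moved from $p+a$ to $a$. Regularity gives $c_a\in\{-1,0,1\}$. Moreover $p+a$ occurs in $\lambda_j$ if $c_a=1$, and $a$ occurs if $c_a=-1$. Finally $\sum_{a\geq t}c_a\geq0$ for all $t$, with equality for $t=0$. So the $a$ with $c_a=1$ can be matched with the $b$ with $c_b=-1$ in such a way that $a>b$ in each pair.
\end{proof}

\section{Wach modules}

Over $\ZZ_p$, identify $\widehat{\mathbb G}_m$ with the Lubin--Tate group $\mathcal F$ for which $[p](s)=ps+s^p$. The subgroup $\mu_{p-1}\subset\ZZ_p^\times$ acts linearly on $s$. Its invariants in $\ZZ_p[[s]]$ are $\ZZ_p[[z]]$, where $z=-s^{p-1}$. Put $E=z-p$, $\varphi=[p]$ and $\gamma=[1+p]$.

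\begin{lem}\label{lem:gamma}
We have $\varphi(z)=zE^{p-1}$ and $\gamma(z)\equiv z+z^2+2z^3\bmod(p,z^4)$. Also $\gamma(E)/E\equiv1\bmod z$, and $\gamma(E)/E\equiv\chi\bmod E$ for some $\chi\equiv1+p\bmod p^2$.
\end{lem}

\begin{proof}
The first formula is immediate. The logarithm of $\mathcal F$ is $s+s^p/(p-p^p)+O(s^{2p-1})$, and all nonlinear terms of $\mathcal F(x,y)$ have degree at least $p$. Hence
\[
\gamma(s)\equiv\mathcal F(s,s^p)\equiv s+s^p-s^{2p-1}\mod(p,s^{3p-2}),
\]
which gives the second formula. Since $\gamma$ fixes the $p$-torsion points of $\mathcal F$, we can write $\gamma(z)-z=zEg$. By the second formula $g\equiv1\bmod(p,z)$. Now $\gamma(E)/E=1+zg$.
\end{proof}

Let $A$ be the ring of integers or the residue field of a finite extension of $\QQ_p$ containing $K$. We enlarge $A$ without comment.

\begin{defn}
A \emph{Wach module} over $A$ is a tuple $(N_j)_{j\in\ZZ/f\ZZ}$ of free $A[[z]]$-modules of rank $n$, with the following data:
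\begin{itemize}
\item semilinear actions of $\gamma$ which are trivial modulo $z$;
\item $\gamma$-equivariant identifications $N_j[1/E]=\varphi^*N_{j-1}[1/E]$.
\end{itemize}
Its \emph{type} $\nu$ is given by the elementary divisors $E^{\nu_{j,i}}$ of $N_j$ relative to $\varphi^*N_{j-1}$. In characteristic zero these are computed after inverting $p$.
\end{defn}

Extending scalars to $A[[s]]$ and inverting $s$ (and completing) gives an \'etale $(\varphi,\Gamma)$-module. If it is the $(\varphi,\Gamma)$-module of $r^\vee$, we call $N$ a Wach module \emph{of $r$}. Taking $\mu_{p-1}$-invariants in \cite[\S III.4]{Ber} gives the following.

\begin{thm}[Wach, Berger]\label{thm:Berger}
In characteristic zero, this construction is a bijection between Wach modules of type $\lambda$ and lattices $r$ in crystalline representations of weight $\lambda$. Moreover $(N/zN)[1/p]=D_{\mathrm{cris}}(r^\vee)$ as $\varphi$-modules.
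\end{thm}

A Wach module is \emph{monomial} if there are bases of the $N_j$ in which $\gamma$ is diagonal and the identifications are monomial matrices. The Wach module of an induced representation is monomial, and its reduction has the same type.

\section{Lattices modulo $p$}\label{sec:lattices}

Put $R=\FF[[z]]$. Fix $G\in1+zM_n(R)$ and write $G\equiv1+z\Theta\bmod z^2$. Let $\gamma$ act on $R^n$ by $m\mapsto\varphi(G)\gamma(m)$; this is the Frobenius pullback of the action with matrix $G$.

A lattice $L\subset R^n$ is \emph{admissible} if $(\gamma-1)L\subset zL$. In that case $z^{-1}(\gamma-1)$ induces a linear operator $\Theta_L$ on $L/zL$. The \emph{Hodge filtration} of $L$ is given by the images $F_t(L)\subset\FF^{\,n}$ of $z^{-t}L\cap R^n$.

Suppose $L$ has type $\nu=(\nu_1\geq\dots\geq\nu_n)$, and put $d_{il}=\nu_i-\nu_l$. Make a constant change of basis so that $F_t=\langle e_i:\nu_i\leq t\rangle$. We call such a basis \emph{adapted}, and always compute the entries of $\Theta$ in it. There is a unique expression
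\[
L=uz^\nu R^n,\qquad u=1+\sum_{m\geq1}z^mX_m,\qquad (X_m)_{il}=0\text{ unless }m<d_{il}.
\]
We write $b_1,\dots,b_n$ for the columns of $uz^\nu$.

\begin{prop}\label{prop:normal}
Suppose $\nu_1-\nu_n\leq2p$.
\begin{enumerate}
\item Admissible lattices of type $\nu$ with the given filtration exist if and only if $\Theta_{il}=0$ whenever $d_{il}>p$. They then form an affine space with coordinates $(X_p)_{il}$, $d_{il}>p$, and $u$ depends polynomially on these and on $G$. We have $X_m=0$ for $m<p-1$. The entry $(X_{p-1})_{il}$ is $\Theta_{il}$ if $d_{il}=p$, and is zero otherwise.
\item In the basis $(b_i)$, the operator $\Theta_L$ is upper triangular with diagonal $\nu$. Its off-diagonal $(i,l)$ entry is zero if $d_{il}<p-1$, and is $-\Theta_{il}$ if $d_{il}=p$.
\item Let $\nu=(a+b,b,0)$ with $a,b\leq p<a+b$, and put $X=(X_p)_{13}$. Then $u=u^0+Xz^pg\,E_{13}$, where $u^0$ and $g\in1+zR$ do not depend on $X$. If $a=b=p$, then
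\[
(\Theta_L)_{13}=t^0-(1+\Theta_{11}-\Theta_{33})X
\]
with $t^0$ independent of $X$.
\end{enumerate}
\end{prop}

\begin{proof}
The matrix of $\gamma$ on $L$ is $z^{-\nu}C\gamma(z)^\nu$, where
\[
C=u^{-1}\varphi(G)\gamma(u)=1+u^{-1}\big(\gamma(u)-u+(\varphi(G)-1)\gamma(u)\big).
\]
So $L$ is admissible if and only if $z^{d_{il}+1}\mid C_{il}$ whenever $d_{il}>0$. The off-diagonal entries of $\Theta_L$ are then the coefficients of $z^{d_{il}+1}$ in $C_{il}$.

If $u\equiv1\bmod z^m$ with $m\leq p-2$, then $C\equiv1+mz^{m+1}X_m\bmod z^{m+2}$. Admissibility forces $X_m=0$. Hence $u\equiv1\bmod z^{p-1}$.

By Lemma~\ref{lem:gamma},
\begin{equation}\label{eq:powers}
\gamma(z^m)-z^m=-z^{m+1}-z^{m+2}+O(z^{m+3})\ \text{ if }m\equiv-1\bmod p,
\qquad \gamma(z^p)-z^p=z^{2p}+O(z^{3p}).
\end{equation}
It follows that
\[
C\equiv1+z^p(\Theta-X_{p-1})-z^{p+1}X_{p-1}\mod z^{p+2}.
\]
This gives the stated condition on $\Theta$, the value of $X_{p-1}$, and (2).

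For $p<m<2p$, the coefficient of $z^{m+1}$ in $C$ is $mX_m$ plus a polynomial in $G$ and the earlier $X_{m'}$. The remaining conditions therefore determine these $X_m$ uniquely. This proves (1).

In (3), the entries $u_{12}$ and $u_{23}$ do not depend on $X$, and $z^p\mid u_{13}$. Modulo $z^{2p+2}$, the terms of $C_{13}$ which involve $u_{13}$ are
\[
\gamma(u_{13})-u_{13}+z^p\big(\Theta_{11}\gamma(u_{13})-\Theta_{33}u_{13}\big).
\]
This expression is linear in $u_{13}$. By \eqref{eq:powers}, we get $g=1$ if $a+b<2p$. If $a=b=p$, we get $g=1+(1+\Theta_{11}-\Theta_{33})z^{p-1}$, and the coefficient of $z^{2p+1}$ gives the last formula.
\end{proof}

In case (3), put $c=X^{-1}$ and $\widetilde e_i=u^0e_i$. Then $L$ has the basis
\begin{equation}\label{eq:limit}
f_1=z^pg\,\widetilde e_1+c\,\widetilde e_3,\qquad f_2=z^b\widetilde e_2,\qquad f_3=z^{a+b-p}\widetilde e_3.
\end{equation}
This family of lattices extends to $c=0$, where its value is $u^0\operatorname{diag}(z^p,z^b,z^{a+b-p})R^3$.

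\begin{lem}\label{lem:limit}
Let $G$ be diagonal, and let $\nu\uparrow\lambda$ be as in Lemma~\ref{lem:disjoint}. Then every diagonal lattice of type $\nu_j$ is a limit of admissible lattices of type $\lambda_j$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:disjoint} it suffices to treat rank two, with $\lambda_j=(d,0)$ and $p<d\leq2p$. Since $G$ is diagonal, the condition on $u_{12}$ is linear and homogeneous. So the lattices $\langle z^de_1,\ e_2+c^{-1}z^pg\,e_1\rangle$ are admissible for a suitable $g\in1+zR$. As $c\to0$ they tend to $\langle z^pe_1,z^{d-p}e_2\rangle$. Exchanging $e_1$ and $e_2$ gives the other diagonal lattice.
\end{proof}

\section{Spaces of Wach modules}\label{sec:spaces}

Take $(h,\rho)=(2p-3,2)$ when proving Theorem~\ref{thm:B}, and $(h,\rho)=(2p,3)$ when $n=3$ and $\lambda$ is restricted. In both cases $\rho(p-1)>h$. Put $D=n(n-1)/2$. We work over a ring of integers $\cO$, and take special fibres over $\FF$.

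\begin{con}
Let $\cB$ be the affine space of matrices $G\equiv1\bmod z$, taken modulo $z^\rho$. The group $\cG$ of invertible matrices modulo $z^\rho$ acts on it by $G\mapsto g^{-1}G\gamma(g)$.

For $G\in\cB$, the matrix $\varphi(G)$ is defined modulo $z^\rho E^{\rho(p-1)}$. Let $Z$ be the projective $\cB$-scheme of lattices $L$, lying between the standard lattice and $E^h$ times it, such that $(\varphi(G)\gamma-1)L\subset zL$. Let $\widetilde Z\to Z$ be the $\cG$-torsor of bases of $L/z^\rho L$. There are two maps $\widetilde Z\to\cB$. The source $s$ is $G$, and the target $t$ is the matrix of $\gamma$ on $L/z^\rho L$.

More generally, a \emph{link} is a finite type scheme $V$ with a map $s\colon V\to\cB$, a $\cG$-torsor $\widetilde V\to V$, and an equivariant map $t\colon\widetilde V\to\cB$. Any scheme over $Z$ of finite type is a link. For links indexed by $\ZZ/m\ZZ$, put
\[
Y(V_1,\dots,V_m)=\Big\{(v_i)\in\prod_i\widetilde V_i:\ t(v_i)=s(v_{i+1})\text{ for all }i\Big\}.
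\]
For subschemes of this scheme we write $\dim'=\dim-m\dim\cG$.
\end{con}

\begin{lem}\label{lem:points}
Points of $Y=Y(Z,\dots,Z)$, with $f$ factors, correspond to Wach modules satisfying $E^h\varphi^*N_{j-1}\subset N_j\subset\varphi^*N_{j-1}$, together with bases of the $N_j/z^\rho N_j$. This is compatible with reduction modulo $p$. The resulting map from the special fibre of $Y$ to $\cX_n$ is continuous.
\end{lem}

\begin{proof}
Given a point over $A$, lift the bases to bases $A_j$ of the lattices. We must lift the $G_j$ to power series satisfying
\[
G_j=A_j^{-1}\varphi(G_{j-1})\gamma(A_j).
\]
These equations hold modulo $z^\rho$. Changing $G_{j-1}$ by $z^\rho M$ changes the right-hand side by $z^\rho E^{\rho(p-1)}A_j^{-1}\varphi(M)\gamma(A_j)$. Since $E^hA_j^{-1}$ is integral and $\rho(p-1)>h$, this is a contraction, so there is a unique lift.

The same argument applies, locally, over any finite type $\FF$-algebra. It produces a family of \'etale $(\varphi,\Gamma)$-modules, and hence a morphism to $\cX_n$.
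\end{proof}

For a mod $p$ Wach module we write $\Theta_j$ for the operator $z^{-1}(\gamma-1)$ on $N_j/zN_j$. Let $\cB_0\subset\cB_{\FF}$ be the locus where the eigenvalues of $\Theta$ lie in $\mathbb F_p$. By Proposition~\ref{prop:normal}(2), the target map on the special fibre of $\widetilde Z$ lands in $\cB_0$.

\begin{lem}\label{lem:orbits}
There are finitely many $\cG$-orbits on $\cB_0$. If $\Theta$ is scalar, then it determines the orbit.
\end{lem}

\begin{proof}
For $\rho=2$ the orbits are the conjugacy classes of $\Theta$. For $\rho=n=3$, write $G=1+z\Theta+z^2\Theta'$. The element $1+zM$ adds $M+[\Theta,M]$ to $\Theta'$. So we must count orbits of the centraliser of $\Theta$ on the cokernel of $1+\operatorname{ad}\Theta$.

With one eigenvalue this cokernel is zero. With two eigenvalues it is zero, or a line on which the centraliser acts nontrivially, or the standard representation of $\GL_2$ up to twist. With three eigenvalues it is a sum of root spaces, and the roots are linearly independent because $p>3$. In every case there are finitely many orbits.
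\end{proof}

For a link $V$ over $\FF$, a point $G\in\cB_0$ and an orbit $o$, let $V(G,o)\subset V$ be the locus with source $G$ and target in $o$.

\begin{lem}\label{lem:count}
Let $V_1,\dots,V_m$ be links over $\FF$ with targets in $\cB_0$.
\begin{enumerate}
\item If all components of $V_i$ have dimension at least $\dim\cB+d_i$, then all components of $Y(V_1,\dots,V_m)$ have $\dim'\geq\sum d_i$.
\item For orbits $o_i$, the locus where $t(v_i)\in o_i$ for all $i$ has $\dim'\leq\sum_i\max_{G\in o_{i-1}}\dim V_i(G,o_i)$.
\end{enumerate}
In particular, suppose there is a function $\epsilon$ on orbits with $\dim V_i(G,o)\leq d_i+\epsilon(G)-\epsilon(o)$ for all $i,G,o$. Then $\dim'Y(V_1,\dots,V_m)\leq\sum d_i$.
\end{lem}

\begin{proof}
For (1), the scheme is cut out of $\prod\widetilde V_i$ by $m\dim\cB$ equations. For (2), map the locus to $\prod o_i$. The fibre over $(G_i)$ is a product of torsors over the $V_i(G_{i-1},o_i)$, under the stabilisers of the $G_i$. Now use $\dim o_i+\dim\operatorname{Stab}(G_i)=\dim\cG$. For the last statement, there are finitely many tuples $(o_i)$, and the terms in $\epsilon$ cancel around the cycle.
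\end{proof}

Let $Z_\nu\subset Z_{\FF}$ be the locus of type $\nu\in\ZZ^n$. By Proposition~\ref{prop:normal}(1) it is irreducible, and it has dimension $\dim\cB+D$ if $\nu$ is regular. For regular $\mu\in\ZZ^n$, let $H_\mu\subset Z$ be the closure of the locus of type $\mu$ in the generic fibre.

\begin{lem}\label{lem:H}
The scheme $H_\mu$ is irreducible and flat over $\cO$, of relative dimension $\dim\cB+D$. Its special fibre contains $\overline Z_\mu$. If a point of the special fibre has type $\nu$, then $\nu\leq\mu$ in the dominance order, and $\nu\equiv\mu\bmod p$ as multisets.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:gamma}, $\gamma$ acts on $(E^m)/(E^{m+1})$ by $\chi^m$, and $\chi$ is not a root of unity. Also $\varphi(G)\equiv1\bmod zE^{p-1}$. So over $\overline\QQ_p[[E]]$ each constant vector $e$ has a unique invariant lift $\widehat e$, depending polynomially on $G$. As $\chi^{p-1}-1$ has valuation one,
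\begin{equation}\label{eq:horizontal}
\widehat e\equiv e+E^{p-1}e'\mod E^p,\qquad\text{with $e'$ integral if $G$ and $e$ are.}
\end{equation}
The $\gamma$-stable lattices of type $\mu$ are those spanned by $E^{\mu_i}\widehat e_i$, for some basis $(e_i)$. They are parametrised by complete flags. The condition at $z=0$ is automatic in the generic fibre. This proves the first claim.

The inequality $\nu\leq\mu$ is semicontinuity. For the congruence, lift the point to an integral point of $H_\mu$, and let $1+zB$ be the matrix of $\gamma$ on $L$. Then $1+pB(p)$ has eigenvalues $\chi^{\mu_i}$. So $\Theta_L\equiv B(p)$ has eigenvalues $\mu_i\bmod p$.

Finally, the special fibre is pure of dimension $\dim\cB+D$. Its intersection with $Z_\mu$ is open in it, and contains the point $(1,z^\mu R^n)$. As $Z_\mu$ is irreducible of the same dimension, it lies in $H_\mu$.
\end{proof}

\begin{prop}\label{prop:lift}
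Suppose that the special fibre of $Y(H_{\lambda_1},\dots,H_{\lambda_f})$ has $\dim'\leq fD$. Then the Wach module at each of its points lifts to a Wach module of type $\lambda$ in characteristic zero.
\end{prop}

\begin{proof}
This scheme is cut out of the flat scheme $\prod\widetilde H_{\lambda_j}$ by $f\dim\cB$ equations. So its local ring at a closed point of the special fibre has dimension at least $1+fD+f\dim\cG$. By hypothesis $p$ is not nilpotent in this ring. Hence the point lifts to the integers of a finite extension of $\QQ_p$, and Lemma~\ref{lem:points} applies.
\end{proof}

\section{Crystalline lifts in arbitrary dimension}

In this section $(h,\rho)=(2p-3,2)$, so the orbits are conjugacy classes. The following count is modelled on the usual one for Springer fibres and Hessenberg varieties \cite{Spa,Tym}.

\begin{prop}\label{prop:hess}
For any type $\nu$, any orbits $o',o\subset\cB_0$ and any $G\in o'$,
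\[
\dim Z_\nu(G,o)\leq D-\tfrac12\dim o'+\tfrac12\dim o.
\]
\end{prop}

\begin{proof}
Let $n_<$ be the number of pairs $(i,l)$ with $0<d_{il}<p$, and $n_>$ the number with $d_{il}>p$.

We first determine the conjugacy class of $\Theta_L$. Its off-diagonal entries have $d_{il}\geq p-1$, so products of two of them vanish. Therefore the entries with $d_{il}\neq p$ can be removed by conjugation. So the class of $\Theta_L$ determines, and is determined by, the ranks of the maps $\operatorname{gr}^F_t\to\operatorname{gr}^F_{t+p}$ induced by $\Theta$.

Let $\mathcal R$ be the variety of tuples of maps with the ranks corresponding to $o$. The $m\times m'$ matrices of rank $y$ form a variety of dimension $y(m+m'-y)$. The square-zero matrices of size $m+m'$ and rank $y$ form an orbit of twice this dimension. Hence
\[
\tfrac12\dim o=n_<+n_>+\dim\mathcal R.
\]

By Proposition~\ref{prop:normal}(1), $Z_\nu(G,o)$ is an affine bundle of rank $n_>$ over a variety $\mathcal H$ of filtrations. Consider triples $(\Theta,F,F^0)$, where $\Theta\in o'$, the filtration $F$ lies in the corresponding variety $\mathcal H$, and $F^0$ is a complete $\Theta$-stable flag. For each $\Theta$, the flags $F^0$ form a variety of dimension $D-\frac12\dim o'$ \cite{Spa}. So the triples form a variety of dimension $\dim\mathcal H+D+\frac12\dim o'$.

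Now fix the relative position of $F^0$ and $F$. Choose a basis in which $F^0$ is standard and which splits $F$, and permute the $\nu_i$ accordingly. The pairs $(F^0,F)$ in this position form an orbit of dimension $D+\#\{i<l:d_{il}>0\}$. For a given pair, $\Theta$ is upper triangular with finitely many possible diagonals. Its entries with $d_{il}>p$ vanish, and those with $d_{il}=p$ give a point of $\mathcal R$. So $\Theta$ varies in dimension at most $\#\{i<l:d_{il}<p\}+\dim\mathcal R$. The total is at most $2D+n_<+\dim\mathcal R$.

Thus $\dim\mathcal H\leq D-\frac12\dim o'+n_<+\dim\mathcal R$. Adding $n_>$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Necessity is Theorem~\ref{thm:BGK}. Conversely, by Lemma~\ref{lem:induced} the representation $\rb$ has a monomial Wach module of some type $\nu\uparrow\lambda$. By Lemmas~\ref{lem:limit} and~\ref{lem:H}, this module is a point of $Y(H_{\lambda_1},\dots,H_{\lambda_f})$.

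Proposition~\ref{prop:hess} allows us to apply Lemma~\ref{lem:count} with $\epsilon(o)=-\frac12\dim o$. So the special fibre has $\dim'\leq fD$. Now use Proposition~\ref{prop:lift} and Theorem~\ref{thm:Berger}.
\end{proof}

\section{Dimension three}\label{sec:three}

From now on $n=3$, $(h,\rho)=(2p,3)$, and $\lambda$ is restricted. Let $\mu=(a+b,b,0)$ be one of the $\lambda_j$. We call $\mu$
\begin{itemize}
\item \emph{singular} if $a=p$ or $b=p$, and \emph{Steinberg} if $a=b=p$;
\item \emph{upper} if $a+b>p$ and $\mu$ is not singular.
\end{itemize}
When $a+b>p$ put $\mu'=(p,b,a+b-p)$. When $a+b\leq p$ we interpret $Z_{\mu'}$ as empty.

For a lattice $L$ of regular type, write its Hodge flag as $\ell\subset P$, so that $\ell=\langle e_3\rangle$ and $P=\langle e_2,e_3\rangle$. The condition $\Theta_{13}=0$ says that $\Theta\ell\subset P$. The \emph{conjugate flag} is $\langle b_1\rangle\subset\langle b_1,b_2\rangle$ in $L/zL$. It is intrinsic, since its terms are the images of $L\cap z^tR^3$, and it is stable under $\Theta_L$.

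\begin{lem}\label{lem:boundary}\hfill
\begin{enumerate}
\item If $\mu$ is singular, then $Z_{\mu'}\subset\overline Z_\mu$.
\item If $\mu$ is upper, then $\Theta_{13}=0$ on $\overline Z_\mu\cap Z_{\mu'}$.
\item In all cases the special fibre of $H_\mu$ is $Z_\mu\cup Z_{\mu'}$.
\end{enumerate}
\end{lem}

\begin{proof}
The only types which are $\leq\mu$ and congruent to $\mu$ are $\mu$ and $\mu'$. By Lemma~\ref{lem:H}, no others occur in $H_\mu$. A lattice in $Z_{\mu'}$ is determined by $G$ and its Hodge filtration, which can be arbitrary.

(1) Here the filtration is not a complete flag, and it can be refined to one with $\Theta\ell\subset P$. Apply \eqref{eq:limit}.

(2) On $Z_\mu$ we have $u\equiv1\bmod z^p$, so $L\subset z^pR^3+z^bP[[z]]+\ell[[z]]$. The existence of a flag with this property and with $\Theta\ell\subset P$ is a closed condition. For $L$ of type $\mu'$, the inclusion forces this flag to be the Hodge flag.

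(3) It remains to show that $Z_{\mu'}\subset H_\mu$ when $\mu$ is upper. Take $G$ and a flag with $\Theta_{13}\neq0$, and lift both to characteristic zero. We obtain an integral point $L$ of $H_\mu$. By \eqref{eq:horizontal}, $L$ is contained in an integral lattice spanned by $E^pe_1$, $E^b(e_2+E^{p-1}e_2')$ and $e_3+E^{p-1}e_3'$. As in (2), the reduction of $L$ therefore has the given Hodge flag. Since $\Theta_{13}\neq0$, its type is not $\mu$, so it is $\mu'$. These points are dense in $Z_{\mu'}$.
\end{proof}

Call $G$, or its orbit, \emph{regular} if $\Theta$ has a cyclic vector. Put $\epsilon(G)=1$ if $\Theta$ is scalar, and $\epsilon(G)=0$ otherwise.

\begin{lem}\label{lem:estimate}
For $V=Z_\mu$ or $Z_{\mu'}$ we have $\dim V(G,o)\leq3+\epsilon(G)-\epsilon(o)$. The inequality is strict in each of the following cases.
\begin{enumerate}
\item We replace $V$ by $\overline Z_\mu\cap Z_{\mu'}$.
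\item $V=Z_\mu$, the orbit $o$ is not regular, and either $G$ is regular or $\mu$ is not singular.
\item $V=Z_\mu$, the point $G$ is regular, and we restrict to Hodge flags which fail to be opposite to some $\Theta$-stable flag.
\end{enumerate}
\end{lem}

\begin{proof}
We use Proposition~\ref{prop:normal} throughout. The flags with $\Theta_{13}=0$ form a variety of dimension $2+\epsilon(G)$.

If $\mu$ is upper, the fibre of $Z_{\mu'}$ over $G$ has dimension $3$ and regular targets. Its intersection with $\overline Z_\mu$ has dimension at most $2+\epsilon(G)$. If $\mu$ is singular, the fibre has dimension $2$ and non-scalar targets, or, in the Steinberg case, is a point. This deals with $Z_{\mu'}$ and with (1).

Suppose $a+b\leq p$. The fibre of $Z_\mu$ is the flag variety, and $\Theta_L$ is never scalar. It is regular unless $a+b=p$ and $\Theta_{13}=0$. This gives the inequality and (2).

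Suppose $a+b>p$. The fibre is parametrised by a flag with $\Theta_{13}=0$ and the coordinate $X$, so it has dimension $3+\epsilon(G)$. The operator $\Theta_L$ fails to be regular in exactly two situations:
\begin{itemize}
\item $a=p$ and $\Theta_{12}=0$, that is, $P$ is $\Theta$-stable;
\item $b=p$ and $\Theta_{23}=0$, that is, $\ell$ is $\Theta$-stable.
\end{itemize}
A regular $\Theta$ has finitely many stable subspaces, so for regular $G$ this locus has dimension at most $2$.

For $\Theta_L$ to be scalar, $\mu$ must be Steinberg, the flag must be $\Theta$-stable, and $(\Theta_L)_{13}$ must vanish. If $G$ is regular, this locus has dimension at most $1$. If $\Theta$ is neither regular nor scalar, its stable flags form a curve, and the dimension is at most $2$. If $\Theta$ is scalar, then $X$ is determined by Proposition~\ref{prop:normal}(3), and the dimension is $3$. This gives the inequality and (2).

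For (3), by (2) we may assume that $o$ is regular. There are finitely many stable flags $\ell'\subset P'$. The flags not opposite to one of them form the irreducible surfaces $\{\ell\subset P'\}$ and $\{\ell'\subset P\}$. This suffices when $a+b\leq p$. If $\Theta_{13}$ vanished on one of these surfaces, then $\Theta$ would be scalar on $P'$ or modulo $\ell'$, contradicting regularity. This suffices when $a+b>p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Lemma~\ref{lem:boundary}(3), the special fibre of $Y(H_{\lambda_1},\dots,H_{\lambda_f})$ consists of all Wach modules of types $\nu\uparrow\lambda$. It contains the reduction of the Wach module of any crystalline representation of weight $\lambda$. By Lemmas~\ref{lem:estimate} and~\ref{lem:count} it has $\dim'\leq3f$. So Proposition~\ref{prop:lift} applies.
\end{proof}

We turn to modularity. Call a mod $p$ Wach module of type $\lambda$ \emph{ordinary} if, for each $j$, the conjugate flag of $N_j$ is opposite to the Hodge flag of $N_{j+1}$. Both are flags in $N_j/zN_j$. Let $\cC_\lambda\subset\cX_3$ be the closure of the set of representations having an ordinary Wach module of type $\lambda$.

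\begin{prop}\label{prop:ordinary}
If $\rb\in\cC_\lambda$, then $\sigma_\lambda\in W(\rb)$.
\end{prop}

\begin{proof}
The conclusion is a closed condition, so we may assume that $\rb$ has an ordinary Wach module of type $\lambda$. Lift it to $N$, of type $\lambda$, by Theorem~\ref{thm:C}.

Reduce the inclusion $N_j\subset\varphi^*N_{j-1}$ modulo the maximal ideal. The resulting map has rank one. Its kernel is the conjugate plane and its image is the Hodge line. By ordinarity, the composite of these maps around the cycle is not nilpotent. So $\varphi^{-f}$ has a unit eigenvalue on $N_0/zN_0$. The same argument for the dual gives an eigenvalue of valuation $\sum_j\lambda_{j,1}$. By the determinant, the third eigenvalue has valuation $\sum_j\lambda_{j,2}$.

Thus the Newton and Hodge polygons coincide, and the lift is an ordinary crystalline representation. Apply Proposition~\ref{prop:global}(3).
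\end{proof}

Put $Y_\lambda=Y(\overline Z_{\lambda_1},\dots,\overline Z_{\lambda_f})$.

\begin{prop}\label{prop:components}
The general point of each irreducible component of $Y_\lambda$ has type $\lambda$. Each component is of one of the following two kinds.
\begin{enumerate}
\item Its general point is ordinary. It then maps into $\cC_\lambda$.
\item No $\Theta_j$ is regular at any of its points. This happens only if every $\lambda_j$ is singular.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:count}(1), each component has $\dim'\geq3f$. Stratify $Y_\lambda$ by the types, the orbits, and the condition in Lemma~\ref{lem:estimate}(3). By Lemma~\ref{lem:count}(2), none of the strict cases of Lemma~\ref{lem:estimate} can occur on a stratum containing a generic point. In particular the type there is $\lambda$.

Suppose some $\Theta_j$ is not regular on this stratum. Then $\lambda_j$ is singular and $\Theta_{j-1}$ is not regular. Continuing around the cycle gives (2), since non-regularity is a closed condition.

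Otherwise all $\Theta_j$ are regular, and each Hodge flag is opposite to every stable flag. In particular it is opposite to the conjugate flag.
\end{proof}

We call components of the second kind \emph{degenerate}.

\section{Singular weights}

Degenerate components need not be generically ordinary. We show that the points we need also lie on other components, or can be reached through another weight.

\begin{prop}\label{prop:singular}
Suppose every $\lambda_j$ is singular. Let $\rb$ be semisimple, with a monomial Wach module of type $\nu\uparrow\lambda$, where $\nu\neq\lambda$. Then $\rb\in\cC_\lambda$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:limit}, the monomial module gives a point $y\in Y_\lambda$. The statement is invariant under duality, which exchanges $a$ and $b$. We distinguish three cases.

\medskip
\noindent\emph{Case 1: $\nu_j\neq\lambda_j$ for some $j$ with $\lambda_j$ not Steinberg.}
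By duality we may assume that $\lambda_j=(p+b,b,0)$ and $\nu_j=(p,b,b)$, with $b<p$.

At a general point of a degenerate component, the Hodge plane $P$ of $N_j$ is stable under $\Theta_{j-1}$. Then $u\equiv1\bmod z^p$, so $N_j\subset z^pR^3+P[[z]]$. The existence of a stable plane with this property is a closed condition. So at each point of a degenerate component where $N_j$ has type $\nu_j$, the plane $F_b(N_j)$ is stable.

Let $Y'\subset Y_\lambda$ be obtained by replacing the $j$-th link with $Z_{\nu_j}$, which has dimension $\dim\cB+2$. All components of $Y'$ have $\dim'\geq3f-1$. The stable planes form a variety of dimension at most $1+\epsilon(G)$, and the target is not scalar. So the locus in $Y'$ where the plane is stable has $\dim'\leq3f-2$.

Hence $y$ is a limit of points which lie on no degenerate component. These points map into $\cC_\lambda$, and so does $y$.

\medskip
\noindent\emph{Case 2: Case 1 does not apply, and some $\lambda_i$ is not Steinberg.}
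We can choose $j<i<j+f$ with the following properties: $\nu_j=(p,p,p)$; $\nu_l=\lambda_l$ is Steinberg for $j<l<i$; and $\nu_i=\lambda_i$ is not Steinberg. By duality we may assume that $\lambda_i=(p+a,p,0)$. Put $m=i-j+1$. We shall replace the $m$ links from $j$ to $i$ by a single link $V$.

Start with $G$, a flag with $\Theta_{13}=0$, and $c\in\mathbb A^1$. Let $L_j$ be the lattice \eqref{eq:limit} for $a=b=p$. When $c\neq0$ we have $f_1=cb_3$, $f_2=b_2$ and $f_3=-c^{-1}b_1$ in $L_j/zL_j$. So Proposition~\ref{prop:normal} gives $\Theta_{L_j}=cM$, where
\begin{equation}\label{eq:M}
Mf_1=-\Theta_{23}f_2+(1+\Theta_{11}-\Theta_{33}-ct^0)f_3,\qquad Mf_2=\Theta_{12}f_3,\qquad Mf_3=0.
\end{equation}
This remains true at $c=0$, where $L_j=z^pR^3$ and $f_l\equiv z^pe_l$ modulo $zL_j$.

A point of $V$ consists of the data above, together with:
\begin{itemize}
\item a flag $F^{j+1}$ in $L_j/zL_j$ for which $M_{13}=0$ and $M_{23}\neq0$, computed in a basis adapted to $F^{j+1}$;
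\item for $j<l<i$, a flag $F^{l+1}$ in $L_l/zL_l$ opposite to the conjugate flag;
\item a value of the coordinate $X$ for $L_i$.
\end{itemize}
We work near $c=0$, in charts on which adapted bases have been chosen. For $j<l\leq i$, the lattice $L_l$ is to have type $\lambda_l$ and Hodge flag $F^l$. For $j<l<i$, its coordinate $X$ is determined as follows.

A basis adapted to $F^{l+1}$ is obtained from $(b_1,b_2,b_3)$ by an upper unipotent matrix. This change of basis preserves the $(1,2)$ and $(2,3)$ entries of $\Theta_{L_l}$. It adds to the $(1,3)$ entry a term independent of $X$. Near $c=0$ the coefficient of $X$ in Proposition~\ref{prop:normal}(3) is invertible. So there is a unique $X$ for which the new $(1,3)$ entry vanishes, and we take this one. The next lattice is then defined.

At each step the $(2,3)$ entry only changes sign. So $(\Theta_{L_i})_{23}=\pm cM_{23}$, and $\Theta_{L_i}$ is regular when $c\neq0$.

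Each component of $V$ has dimension at least
\[
\dim\cB+2+1+2+3(m-2)+1=\dim\cB+3m.
\]
On $V$ the operator $M$ is nonzero and nilpotent, so $F^{j+1}$ varies in a surface. The part of $V(G,o)$ where $c=0$ therefore has dimension at most $3m-1+\epsilon(G)$, and $o$ is not scalar.

Let $Y'$ be the cycle formed by $V$ and the remaining links of $Y_\lambda$. It maps to $Y_\lambda$. By Lemma~\ref{lem:count}, its components have $\dim'\geq3f$, while the locus $c=0$ has $\dim'\leq3f-1$. So the locus $c\neq0$ is dense. There $\Theta_i$ is regular. By Proposition~\ref{prop:components}, all of $Y'$ maps into $\cC_\lambda$.

It remains to reach $y$. At $y$ we have $\Theta_l=0$ for $j\leq l<i$. By Lemma~\ref{lem:orbits}, the stabiliser of each such $G_l$ surjects onto $\GL_3$, and hence so does its identity component. Keep all the pairs $(G_{l-1},L_l)$ fixed, and vary the bases of $L_j,\dots,L_{i-1}$ by these identity components. This gives an irreducible family in $Y_\lambda$ through $y$, in which the flags $F^{j+1},\dots,F^i$ take arbitrary positions. It suffices to show that a general member comes from a point of $Y'$ with $c=0$.

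For a general member the flags $F^{j+2},\dots,F^i$ are opposite to the conjugate flags. The intermediate coordinates $X$ are the prescribed ones, because $\Theta_l=0$. So we need only find the initial flag $\ell\subset P$.

Put $\Theta=\Theta_{j-1}$. Since $p>3$, it has an eigenvalue $\theta$ such that $\theta+1$ is not an eigenvalue. Let $P$ be a stable plane with quotient eigenvalue $\theta$. For any line $\ell\subset P$, equation \eqref{eq:M} at $c=0$ shows that $M$ has kernel $P$ and image $(1+\theta-\Theta)\ell$. Write $F^{j+1}=(\ell''\subset P'')$. As this flag is general, $\ell''\not\subset P$. Take
\[
\ell=(1+\theta-\Theta)^{-1}(P\cap P'').
\]
Then $M\ell''=P\cap P''$, which lies in $P''$ and differs from $\ell''$. This says that $M_{13}=0$ and $M_{23}\neq0$, as required.

\medskip
\noindent\emph{Case 3: every $\lambda_j$ is Steinberg.}
Let $\mu$ be the weight with $\mu_j=(p+1,1,0)$ for all $j$. We show that $\rb\in\cC_\mu$ and that $\cC_\mu\subset\cC_\lambda$.

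Write the monomial module $N$ as $e_{j,i}=z^{\nu_{j,i}}\varphi(e_{j-1,w_j(i)})$, up to units. Choose indices $k_j$, and put $N'_j=zN_j+Re_{j,k_j}$. This is again a monomial Wach module of $\rb$. With $k'_j=w_j^{-1}(k_{j-1})$, its exponents are
\[
(\nu_{j,i}-p+p\delta_{i,k_j'})+(1-\delta_{i,k_j}).
\]
If $\nu_j=\lambda_j$, choose $k_{j-1}$ so that $\nu_{j,k'_j}=0$. Then $N'_j$ has type $(p+1,1,0)$ or $(p,1,1)$. If $\nu_j=(p,p,p)$, choose $k_{j-1}$ so that $k'_j=k_j$. Then $N'_j$ has type $(p,1,1)$.

These choices can be made consistently by going backwards from an index with $\nu_j=\lambda_j$. If there is no such index, then $\rb$ is a twist of a sum of unramified characters, and we may take $w=1$ and $k_j$ constant. Case 1, applied to $\mu$, now gives $\rb\in\cC_\mu$.

Finally let $N$ be any ordinary Wach module of type $\mu$. Put $N'_j=N_j+z^{-1}\langle b_1,b_2\rangle$. The conjugate plane is the generalised $1$-eigenspace of $\Theta_j$, and $\Theta_j$ preserves it. So $\gamma$ acts trivially on $N'_j/zN'_j$, and $N'$ is a Wach module of the same representation.

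Choose a basis $(e_i)$ of $N_{j-1}$ adapted to the Hodge flag of $N_j$, with conjugate flag $\langle e_1\rangle\subset\langle e_1,e_2\rangle$. Then $N'_{j-1}$ has basis $z^{-1}e_1,z^{-1}e_2,e_3$. Relative to its Frobenius pullback, $N'_j$ has matrix
\[
z^{(p,p,0)}\,u\,z^{(p,0,0)}=u'z^{(2p,p,0)},
\]
with $u'\equiv1\bmod z$ upper unipotent. So $N'$ has type $\lambda$, and the Hodge flag of $N'_j$ is $\langle e_3\rangle\subset\langle z^{-1}e_2,e_3\rangle$. Modulo $e_3$, the conjugate flag of $N'_{j-1}$ is $\langle z^{-1}e_1\rangle\subset\langle z^{-1}e_1,z^{-1}e_2\rangle$. The two flags are opposite, so $N'$ is ordinary. Hence $\cC_\mu\subset\cC_\lambda$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Proposition~\ref{prop:global}(1) and Theorem~\ref{thm:BGK} give
\[
W(\rb)\subset\Wcr(\rb)\subset\Wexp(\rb).
\]
Let $\sigma_\lambda\in\Wexp(\rb)$. By Lemma~\ref{lem:induced}, $\rb$ is the reduction of an induced representation of some weight $\nu\uparrow\lambda$. By Lemma~\ref{lem:limit}, the resulting monomial Wach module is a point of $Y_\lambda$.

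If some $\lambda_j$ is not singular, then $\rb\in\cC_\lambda$ by Proposition~\ref{prop:components}. If every $\lambda_j$ is singular and $\nu\neq\lambda$, then $\rb\in\cC_\lambda$ by Proposition~\ref{prop:singular}. In both cases Proposition~\ref{prop:ordinary} gives $\sigma_\lambda\in W(\rb)$.

It remains to treat the case where every $\lambda_j$ is singular and $\nu=\lambda$. No dominant weight other than $\lambda$ is then both regular and strongly linked to $\lambda$. By the strong linkage principle and Steinberg's tensor product theorem \cite[II.6.13, II.3.17]{Jan}, $V_\lambda$ is irreducible. The induced lift has weight $\lambda$ and is potentially diagonalisable. So Proposition~\ref{prop:global}(2) applies.
\end{proof}

Corollary~\ref{cor:global} follows from Theorems~\ref{thm:A} and~\ref{thm:BLL}(2).

\end{document}
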